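\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[hmargin=2.5cm,vmargin=3cm,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}
\newcommand{\eps}{\varepsilon}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\dm}{\,d\mathsf{m}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\Op}{\mathrm{Op}S}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
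\title{Persistence and loss of Bose--Einstein condensation\\ in the semiclassical mean-field limit of the Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when a condensate of $N=1/\eps$ bosons with Coulomb repulsion survives the many-body dynamics, as $\eps$ and the Planck constant $h$ tend to zero together. For factorized WKB data it survives if and only if $\eps=o(h^2)$. In the whole high-density range $\eps=o(h^{3/2})$, the reduced density matrices are described by a wave function with an explicit Gaussian random phase. Beyond the threshold, all the mass moves to an intermediate scale, where the momenta follow a $1$-stable law. Screened data with the same initial limit stay condensed as long as $\eps\le h^{3/2}|\log h|^{-25}$. The proofs rest on an approximate symmetry, which controls phase coherence at energies far above the kinetic gap.
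\end{abstract}

\bigskip\noindent
{\it Keywords and phrases:} Bose--Einstein condensation, reduced density matrices, multiscale measures, Coulomb gas, modulated energy.\\
{\it 2020 Mathematics subject classification:} 81V70, 81Q20, 82C10, 35Q55.

\section{Introduction}

\paragraph{Motivations:}
The reduced density matrices of a large Bose system can converge weakly and yet lose mass. Ammari, Breteaux and Nier \cite{ABN} locate the missing mass by tying the inverse particle number $\eps$ to a semiclassical parameter $h$. The limit then splits into a quantum part, which is the condensate, a macroscopic part, and a part living at intermediate scales. Their examples involve neither interaction nor time. We ask what an interacting evolution does to this decomposition. In particular, for which relations $\eps=\eps(h)$ does a condensate remain a condensate?

We answer this for the three-dimensional repulsive Coulomb gas without cutoff, started from a WKB condensate $\psi_0$, on any time interval where the limiting fluid is smooth.
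\begin{itemize}
\item For the initial state $\psi_0^{\otimes N}$ and an \emph{arbitrary} relation $\eps(h)\to0$, the Hartree approximation holds in trace norm if and only if $\eps/h^2\to0$ (Theorem~\ref{th:threshold}).
\item For $\eps\ll h^{3/2}$, the same state is described by the mixture
\begin{equation}\label{eq:informal}
\Gamma_t^{(p)}\approx\E\,\big|\psi_te^{i\sqrt\eps\,\theta_t/h}\big\rangle\big\langle\psi_te^{i\sqrt\eps\,\theta_t/h}\big|^{\otimes p},
\end{equation}
where $\psi_t$ is the WKB wave function and $\theta_t$ is an explicit Gaussian field carried by the flow. When $\eps\gg h^2$, no one-particle state stays macroscopically occupied, and the whole mass is found at the length scale $h^2/\eps$ (Theorem~\ref{th:gauss}).
\item If the initial charge fluctuations are screened by a Jastrow factor, the Hartree approximation holds in trace norm for $\eps\le h^{3/2}|\log h|^{-25}$ (Theorem~\ref{th:screened}). Both families are completely condensed in $\psi_0$ at time zero. Hence the multiscale limit at time $t$ is not determined by its initial value.
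\end{itemize}
The length $h^2/\eps$ is the Bohr radius. The condition $\eps\ll h^{3/2}$ says that it is much larger than the interparticle distance, so this condition is exactly the high-density regime.

For fixed $h$, the mean-field limit with Coulomb interaction is well understood, see e.g.\ \cite{EY,RoSc,KP,AN}. The quantitative bounds deteriorate exponentially as $h\to0$. Joint limits for macroscopic observables are proved in \cite{GrMP,GMP} for regular interactions, and mixed states are studied in \cite{CLS,GLW}. The closest result is that of Golse and Paul \cite{GP}. Using the modulated energy of \cite{Se}, they derive the Euler--Poisson system from the quantum Coulomb gas with no relation between $\eps$ and $h$. This identifies the semiclassical measure, which does not detect condensation.

To deduce condensation from an energy bound by the Poincar\'e inequality, one needs an energy per particle $o(h^2)$. With the sharp error $\eps^{2/3}$ of \cite{RS}, this means $\eps\ll h^3$. Our main estimate, Theorem~\ref{th:main}, works with an energy $o(h)$. It displaces one particle and compensates by a small displacement and a small change of momentum of all the others. For a suitable compensation, this operation almost commutes with the dynamics. The idea is a time-dependent form of the backflow of Feynman and Cohen \cite{FC} and of the collective variables of Bohm and Pines \cite{BP}. In physics, states of the form \eqref{eq:informal} are called quasi-condensates, see \cite{MC}.

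\paragraph{Framework:}
Let $M=(\mathbb R/\mathbb Z)^3$, and let $g$ solve $-\Delta g=\delta_0-1$ with $\int g=0$. For a real $U\in C^\infty(M)$, $N=1/\eps$ and $h\in(0,1]$, we consider normalized symmetric solutions of
\[
ih\partial_t\Psi_t=H\Psi_t,\qquad H=\sum_{j=1}^N\Big(-\frac{h^2}2\Delta_{x_j}+U(x_j)\Big)+\eps\sum_{i<j}g(x_i-x_j).
\]
The operator $H$ is self-adjoint on $H^2(M^N)$. The $p$-particle reduced density matrix of $\Psi_t$, normalized to have trace one, is $\Gamma^{(p)}_t$. We fix a smooth solution on $[0,T]\times M$ of the Euler--Poisson system
\begin{equation}\label{eq:EP}
\partial_t\rho+\dv(\rho\nabla S)=0,\qquad \partial_tS+\tfrac12|\nabla S|^2+U+g*\rho=0,
\end{equation}
with $\rho>0$ and $\int\rho=1$, and we set $\psi_t=\sqrt{\rho_t}\,e^{iS_t/h}$.

Constants in $\lesssim$ and $O(\cdot)$ depend only on $p$, $T$, $U$ and this solution. The bracket $\langle\cdot,\cdot\rangle$ denotes the scalar product, conjugate-linear in its first argument, and also the pairing of real measures with functions. For operators, $\|\cdot\|$ is the operator norm. We write $|z|$ for the distance from $z\in M$ to $0$, and $|\bz|=\max_a|z_a|$ for $\bz\in M^p$.

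\paragraph{Outline:}
Section~\ref{se:frame} moves the problem to the frame of the fluid and introduces the modulated energy and a local version of it. Section~\ref{se:linear} studies the linearized fluid equations and defines the random phase. Section~\ref{se:main} proves the main estimate for general initial states. Section~\ref{se:examples} applies it to factorized states and to screened states. The Appendix proves the electrostatic inequalities.

\section{Reduced density matrices and modulated energy}\label{se:frame}

\subsection{The frame of the fluid}

By Moser's theorem \cite{Mo}, there is a diffeomorphism $X_0$ of $M$ which pushes $dq$ forward to $\rho_0\,dx$. Let $\partial_tX_t=\nabla S_t\circ X_t$. Then $X_t$ pushes $dq$ forward to $\rho_t\,dx$, and
\[
\mathcal U_tf=\psi_t\,(f\circ X_t^{-1})
\]
defines a unitary operator on $L^2(M)$ with $\mathcal U_t1=\psi_t$. Put
\[
m=(DX_t)^{-1}(DX_t)^{-T},\qquad Q=-\frac{\Delta\sqrt{\rho_t}}{2\sqrt{\rho_t}}\circ X_t,\qquad w^0(q,q')=g\big(X_t(q)-X_t(q')\big).
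\]
Substitution and \eqref{eq:EP} show that $\phi_t=(\mathcal U_t^*)^{\otimes N}\Psi_t$ solves, after multiplication by a time-dependent phase,
\begin{equation}\label{eq:H}
ih\partial_t\phi_t=\mathbb H\phi_t,\qquad \mathbb H=\sum_{j=1}^N\big(\mathsf T_j+h^2Q(q_j)\big)+NF,\qquad \mathsf T=-\frac{h^2}2\dv m\nabla,
\end{equation}
where
\[
F=\eps^2\sum_{i<j}w^0(q_i,q_j)-\eps\sum_j\int w^0(q_j,q)\,dq+\frac12\iint w^0 .
\]
We usually leave out the time variable.

\begin{definition}
The reduced density matrices of $\phi_t$ are denoted by $\gamma_t^{(p)}$. Thus
\[
\Gamma_t^{(p)}=\mathcal U_t^{\otimes p}\gamma_t^{(p)}(\mathcal U_t^*)^{\otimes p},\qquad \gamma_t^{(p)}(\bq,\bq')=\langle\phi_t(\bq',\cdot),\phi_t(\bq,\cdot)\rangle .
\]
For $0<R\le1$, the size of a kernel $\gamma$ on $M^p\times M^p$ at the scale $R$ is
\[
\|\gamma\|_R=\int|\gamma(\bq,\bq+\bz)|\dm,\qquad d\mathsf m=R^{-3p}\,1_{|\bz|\le R}\,d\bq\,d\bz .
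\]
\end{definition}
By the singular value decomposition, $\int|\gamma(\bq,\bq+\bz)|\,d\bq\le\Tr|\gamma|$. For $R=1$, $\|\gamma\|_R$ is the $L^1$ norm of the kernel. We shall also use that density matrices which converge weakly to a density matrix converge in trace norm \cite{De}.

\subsection{Modulated energy}

Let $G_s$ be the heat kernel of $M$, and let $\eps^{1/3}\le\ell\le1$. We split
\[
g=g^>+g^<-2\ell^2,\qquad g^>=g*G_{2\ell^2},\qquad g^<=\int_0^{2\ell^2}G_s\,ds\ge0 .
\]
This gives $w^0=w+v-2\ell^2$, where $w$ comes from $g^>$ and $v$ from $g^<$. The operators with kernels $w^0$ and $w$ are $W^0$ and $W$. The function $\bar v=\int v(\cdot,q)\,dq=(g^<*\rho)\circ X$ is $O(\ell^2)$ in $C^1$.

For a configuration $Y=(y_1,\dots,y_n)$ with $N-p\le n\le N$, set
\[
\mu_Y=\eps\sum_j\delta_{y_j},\qquad \nu_Y=\mu_Y-dq,\qquad E_Y=\nabla g*G_{\ell^2}*(X_\#\nu_Y),
\]
\[
\cV(Y)=\frac1{2\eps}\langle\nu_Y,W\nu_Y\rangle+\eps\sum_{i<j}v(y_i,y_j)-\sum_j\bar v(y_j).
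\]
Note that $\langle\nu_Y,W\nu_Y\rangle=\int|E_Y|^2$. When $n=N$ we drop the index $Y$. In that case $NF-\cV$ does not depend on the configuration. Since $\eps g^>(0)\lesssim\eps/\ell\le\ell^2$, we also have
\begin{equation}\label{eq:Fl}
F=F_\ell+O(\ell^2),\qquad F_\ell=\frac12\int|E|^2+\eps^2\sum_{i<j}v(q_i,q_j)\ge0 .
\end{equation}
We use the notation
\[
v_*(z)=|z|^{-1}(1+|z|/\ell)^{-4},\qquad \omega(z)=\ell^{-3}(1+|z|/\ell)^{-5},\qquad k^\sharp(y)=\sup_{|y'-y|\le2\ell}k(y'),
\]
\[
\|\nu\|_{(\ell)}=\inf_{\nu=\nu_1+\nu_2}\big(\|\nu_1\|_{H^{-1}}+\ell^{-1}\|\nu_2\|_{H^{-2}}\big),\qquad D_\xi=\eps\sum_j\xi(y_j)\cdot\nabla_{y_j}.
\]

\begin{definition}
A \emph{weight} is a function $\kappa>0$ on $M$ such that $\kappa(y)\le(1+|y-y'|/\ell)^4\kappa(y')$ for all $y,y'$. The associated local mass and local energy are
\[
\cM(Y)=\int\kappa\,d\mu_Y,\qquad
\cA(Y)=\int\kappa\,|E_Y\circ X|^2+\eps^2\sum_{i\ne j}\kappa(y_i)v_*(y_i-y_j)+\ell^2\Big(\cM(Y)+\int\kappa\Big).
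\]
\end{definition}

The next lemma is a weighted version of the commutator estimates of \cite{Se,RS}. Splitting the potential for this purpose follows \cite{HRS}. It is proved in Appendix~\ref{se:app}.

\begin{lem}\label{le:coulomb}
Let $\eps^{1/3}\le\ell\le1$.
\begin{enumerate}
\item For every configuration of $N$ distinct points and every function $k\ge0$,
\begin{gather}
\iint k(y-y')\,d\mu(y)d\mu(y')\lesssim\|k^\sharp\|_{L^1}\,(1+\ell^{-2}F_\ell),\label{eq:pairs}\\
\eps^2\sum_{i\ne j}v_*(q_i-q_j)+\|\nu\|_{(\ell)}^2+|\partial_tF|\lesssim F_\ell+\ell^2.\label{eq:global}
\end{gather}
\item Let $\kappa$ be a weight and let $\xi$ be a smooth vector field with $|\xi|+|\nabla\xi|\lesssim\kappa$. For $N-p\le n\le N$,
\begin{gather}
\ell^2\,\|\omega*(\sqrt\kappa\,\mu_Y)\|_{L^2}^2\lesssim\cA,\label{eq:dens}\\
D_\xi\cV=-\langle\nu_Y,W\dv\xi\rangle+O(\cA).\label{eq:comm}
\end{gather}
\end{enumerate}
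\end{lem}

The modulated energy per particle is $\mathcal E(t)=\langle\phi_t,(\mathsf T_1+F)\phi_t\rangle$. Its propagation is the argument of \cite{GP}.

\begin{prop}\label{pr:energy}
Let $\phi_0\in H^2(M^N)$ and $\max\{\mathcal E(0),\eps^{2/3},h^2\}\le\en\le1$. For $t\in[0,T]$ and $\sqrt\en\le\ell\le1$,
\[
\|h\nabla_1\phi_t\|^2\lesssim\en,\qquad \langle\phi_t,F_\ell\,\phi_t\rangle\lesssim\ell^2 .
\]
\end{prop}
\begin{proof}
We have $\phi\in C^0(H^2)\cap C^1(L^2)$, and the quadratic form of $\mathbb H$ is $C^1$ in $t$. Hence $\frac d{dt}\langle\mathbb H\rangle=\langle\partial_t\mathbb H\rangle$. Put $\ell_0=\eps^{1/3}$. By \eqref{eq:Fl},
\[
\eps\langle\mathbb H\rangle=\langle\mathsf T_1+F_{\ell_0}\rangle+O(\en).
\]
By \eqref{eq:global}, the derivative of the left-hand side is $O(\langle\mathsf T_1+F_{\ell_0}\rangle+\en)$. Gronwall's lemma gives $\langle\mathsf T_1+F_{\ell_0}\rangle\lesssim\en$. Finally $F_\ell=F_{\ell_0}+O(\ell^2)$ by \eqref{eq:Fl}.
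\end{proof}

\begin{remark}\label{re:hartree}
Up to a phase, $\psi_t$ is within $O(h)$ in $L^2$ of the solution $\psi^H_t$ of the Hartree equation with initial value $\psi_0$ (compare \cite{AC}). Indeed, let $f=\mathcal U_t^*\psi_t^H$ and $n=|f|^2-1$. The energy $\langle f,\mathsf Tf\rangle+\frac12\langle n,W^0n\rangle+h^2\langle n,Q\rangle$ vanishes at $t=0$, and its derivative is $O(\langle f,\mathsf Tf\rangle+\|n\|_{H^{-1}}^2+h^4)$. Gronwall's lemma gives $\|\nabla f\|\lesssim h$. We therefore state all results in terms of $\psi_t$.
\end{remark}

\section{Linearized flow and random phase}\label{se:linear}

\subsection{The linearized Euler--Poisson system}

Let $\Op^a$ denote the pseudodifferential operators of order $a$ on $M$. A family of operators $B$, depending on $\ell$ and possibly on other parameters, belongs to $\sT^{-a}$ if $\ell^kB$ is bounded in $\Op^{-a-k}$ for every $k\ge0$. These classes are stable under adjoints, and composition with a bounded family in $\Op^b$ raises the order by $b$. The operator $W$ is obtained from the Fourier multiplier $|\zeta|^{-2}e^{-2\ell^2|\zeta|^2}$ by a smooth change of variables and a multiplication by $\rho$. Hence $W\in\sT^{-2}$.

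For $B\in\sT^{-a}$ with $a\in\{0,1,2\}$, the usual kernel estimates read
\begin{equation}\label{eq:kernel}
|\nabla_{y,q}^jB(y,q)|\le C_j\,(\ell+|y-q|)^{a-3-j}.
\end{equation}
For $B\in\sT^{-1}$, the Sobolev embedding on balls of radius comparable to $\ell$ gives
\begin{equation}\label{eq:sharp}
\big\|(|B\nu|^2)^\sharp\big\|_{L^1}\lesssim\sum_{j=0}^2\ell^{2j}\|B\nu\|_{H^j}^2\lesssim\|\nu\|_{(\ell)}^2 .
\end{equation}

In the frame of the fluid, the linearization of \eqref{eq:EP} is
\begin{equation}\label{eq:lin}
\partial_tn+\dv(m\nabla\theta)=0,\qquad \partial_t\theta+W^0n=0 .
\end{equation}
For the solution with initial value $(n_0,0)$ we write $\theta(t)=K_tn_0$. Replacing $W^0$ by $W$ defines $K_t^\ell$ in the same way. For $\zeta\in\mathbb R^3\setminus\{0\}$, define $k_t(q,\zeta)$ by the ordinary differential equations
\begin{equation}\label{eq:ode}
\partial_t\hat n=(\zeta\cdot m\zeta)\,k,\qquad \partial_tk=-\frac{\rho_t(X_t(q))}{\zeta\cdot m\zeta}\,\hat n,\qquad \hat n_0=1,\quad k_0=0 .
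\end{equation}
The function $k_t$ is real, even in $\zeta$ and homogeneous of degree $-2$.

\begin{lem}\label{le:lin}
Let $0<t\le T$.
\begin{enumerate}
\item The family $K_t/t$ is bounded in $\Op^{-2}$, and $K_t$ has principal symbol $k_t$. Moreover
\[
\|K_t-K_t^\ell\|_{L^2\to L^\infty}\lesssim t\sqrt\ell,\qquad \big\|K_t+t\,W^0|_{t=0}\big\|_{L^2\to L^\infty}\lesssim t^2 .
\]
\item For a real measure $\sigma$, the solution on $0\le s\le t$ of
\begin{equation}\label{eq:adj}
\partial_s\alpha+W\dv\xi=W\sigma,\qquad \partial_s\xi+m\nabla\alpha=0,\qquad \alpha(t)=0,\quad\xi(t)=0
\end{equation}
is $\alpha(s)=B_s\sigma$, $\xi(s)=B'_s\sigma$, with $B_s/t\in\sT^{-2}$, $B_s'/t\in\sT^{-1}$ and $B_0=(K_t^\ell)^*$.
\end{enumerate}
\end{lem}
\begin{proof}
In the variables $(n,(1-\Delta)\theta)$, the generator of \eqref{eq:lin} is bounded in $\Op^0$. The same is true with $W$ in place of $W^0$, uniformly in $\ell$. By Beals' criterion \cite{Be}, the topology of $\Op^0$ is defined by norms of iterated commutators. By Leibniz' rule, each such norm of a product of $j$ generators is at most $C^j$. So the Dyson series of the propagators $P^0(t,s)$ and $P^\ell(t,s)$ converge in $\Op^0$. By Duhamel's formula, $P^0$ agrees modulo $\Op^{-1}$ with the quantization of the propagator of the principal symbol. This gives the first assertion and the expansion of $K_t$ at $t=0$.

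Return to the variables $(n,\theta)$. The diagonal entries of the propagators are still of order $0$, and
\[
K_t-K_t^\ell=\int_0^tP^0_{\theta\theta}(t,s)\,(W-W^0)\,P^\ell_{nn}(s,0)\,ds .
\]
This operator is $O(t\ell^2)$ on $L^2$ and $O(t)$ from $L^2$ to $H^2$. Agmon's inequality $\|f\|_\infty\lesssim\|f\|_{L^2}^{1/4}\|f\|_{H^2}^{3/4}$ completes the proof of 1.

The pair $(\dv\xi,\alpha)$ solves the system defining $P^\ell$, with source $(0,W\sigma)$. Hence
\[
B_s=-\int_s^tP^\ell_{\theta\theta}(s,s')\,W\,ds',\qquad B'_s=\int_s^tm\nabla B_{s'}\,ds',
\]
and these operators lie in the stated classes. If $(n,\theta)$ solves the homogeneous system with $W$, then
\[
\frac d{ds}\big(\langle n,\alpha\rangle+\langle\nabla\theta,\xi\rangle\big)=\langle\sigma,Wn\rangle=-\frac d{ds}\langle\sigma,\theta\rangle .
\]
Integrating over $[0,t]$ with $\theta(0)=0$ gives $\langle n_0,\alpha(0)\rangle=\langle\sigma,K_t^\ell n_0\rangle$.
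\end{proof}

\subsection{The Gaussian phase}

Let $\Pi$ be the orthogonal projection onto the functions of mean zero. For $\bq,\bq'\in M^p$ we always write
\begin{equation}\label{eq:sigma}
\sigma=\sum_{a=1}^p(\delta_{q_a}-\delta_{q_a'}).
\end{equation}

\begin{definition}
The random phase $\theta_t$ is the image of a real white noise under $K_t\Pi$. We set $\cG_t^{(p)}=\E\,|e^{i\sqrt\eps\theta_t/h}\rangle\langle e^{i\sqrt\eps\theta_t/h}|^{\otimes p}$, that is,
\[
\cG_t^{(p)}(\bq,\bq')=\exp\Big(-\frac{\eps}{2h^2}\,\|\Pi K_t^*\sigma\|_{L^2}^2\Big).
\]
\end{definition}
Since $H^2\subset C^{1/2}$, we have
\begin{equation}\label{eq:holder}
\|K_t^*(\delta_q-\delta_{q'})\|_{L^2}\lesssim t\,|q-q'|^{1/2}.
\end{equation}
In particular $\theta_t$ has a continuous version. Its small-scale structure is governed by
\[
d_t(q,z)=\int_{\mathbb R^3}(1-\cos z\cdot\zeta)\,k_t(q,\zeta)^2\,\frac{d\zeta}{(2\pi)^3},\qquad z\in\mathbb R^3 .
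\]
This function is homogeneous of degree one in $z$. By the L\'evy--Khintchine formula, $e^{-d_t(q,\cdot)}$ is the Fourier transform of a symmetric $1$-stable probability measure $\pi_{t,q}$. We call $t$ \emph{regular} if $k_t(q,\cdot)\not\equiv0$ for almost every $q$. For such $q$ we have $d_t(q,z)>0$ for $z\ne0$, and $\pi_{t,q}$ has a density.

\begin{lem}\label{le:scaling}
For all $t,q,z$,
\[
\lim_{R\to0}\frac1{2R}\|\Pi K_t^*(\delta_q-\delta_{q+Rz})\|_{L^2}^2=d_t(q,z).
\]
All small $t>0$ are regular, and at most countably many $t\in[0,T]$ are not.
\end{lem}
\begin{proof}
The kernel of $K_t\Pi K_t^*$ is $\sum_{\zeta}e^{i(q-q')\cdot\zeta}k_t(q,\zeta)^2$, summed over $\zeta\in2\pi\mathbb Z^3\setminus\{0\}$, plus the kernel of an operator of order $-5$. The latter is of class $C^{1,1/2}$. Thus
\[
\|\Pi K_t^*(\delta_q-\delta_{q'})\|^2=\sum_\zeta\big(1-\cos(q-q')\cdot\zeta\big)\big(k_t(q,\zeta)^2+k_t(q',\zeta)^2\big)+O(|q-q'|^{3/2}).
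\]
For $q'=q+Rz$, the sum divided by $2R$ is a Riemann sum for $d_t(q,z)$, with integrand dominated by $C\min(|\zeta|^{-2},|\zeta|^{-4})$.

Fix $\zeta\neq0$. In \eqref{eq:ode}, $k$ and $\partial_tk$ never vanish together. By compactness, the zeros of $t\mapsto k_t(q,\zeta)$ are separated by a distance independent of $q$. So there is no zero for small $t>0$, and the sum over $t\in[0,T]$ of the measures of $\{q:k_t(q,\zeta)=0\}$ is finite.
\end{proof}

\section{Mean-field asymptotics above the kinetic gap}\label{se:main}

In this section the initial state is arbitrary, except for a bound on its energy.

\begin{hyp}\label{hyp}
The function $\phi_0\in H^2(M^N)$ is symmetric and normalized, and $\en$ is a number such that $\max\{\mathcal E(0),\eps^{2/3},h^2\}\le\en\le1$.
\end{hyp}

We fix $t\in(0,T]$ and $p<N$, and we choose
\[
\eta=\en/h,\qquad \ell=\max\{\en^{1/2},h^{1/3}\en^{1/6}\},\qquad \delta=t\ell^2/h=t\max\{\eta,\eta^{1/3}\}.
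\]
The following consequences of this choice will be used repeatedly:
\begin{equation}\label{eq:param}
\begin{gathered}
\eps^{1/3}\le\sqrt\en\le\ell\le1,\qquad h\sqrt\en\le\ell^3,\qquad \max\Big\{\frac{\eps}{\ell^2},\frac{h\eps}{\ell^4}\Big\}\le\sqrt\en,\\
t\max\Big\{\sqrt{\frac\eps{\ell^3}},\ \frac{\eps}{h\ell},\ \frac{\sqrt{\eps\ell}}h\Big\}\le\delta .
\end{gathered}
\end{equation}
For $\bq,\bz\in M^p$ and $\bq'=\bq+\bz$, let $(\alpha,\xi)$ solve \eqref{eq:adj} with the source \eqref{eq:sigma}. On functions of $Y\in M^{N-p}$, define the self-adjoint operator $\Theta_s$ by
\begin{equation}\label{eq:Theta}
i\Theta_s=\frac ih\langle\nu_Y,\alpha(s)\rangle+\eps\sum_j(\cL_{\xi(s)})_j,\qquad \cL_\xi=\xi\cdot\nabla+\tfrac12\dv\xi .
\end{equation}
The unitary $e^{i\Theta_s}$ is the compensation described in the introduction. It depends only on the linearized fluid equations, so the next theorem computes $\gamma_t^{(p)}$ directly from the initial state.

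\begin{thm}\label{th:main}
Assume Hypothesis~\ref{hyp}. Let $\ell\le R\le1$ and $\Lambda=1+\log(R/\ell)$. For every function $A(\bq,\bz)$ with $|A|+\ell|\nabla_\bq A|\le1$,
\[
\Big|\int A\,\Big(\gamma_t^{(p)}(\bq,\bq')-\big\langle\phi_0(\bq',\cdot),e^{i\Theta_0}\phi_0(\bq,\cdot)\big\rangle\Big)\dm\Big|\lesssim(\delta\Lambda^2)^{1/5}.
\]
\end{thm}

The proof needs two lemmas and some notation. We call $q_1,\dots,q_p$ the tagged particles. Unless stated otherwise, $\nabla_\bq$ is taken at fixed $\bz$, and $|\bz|\le R$. Let $r(y)$ be the distance from $y$ to the set of the $2p$ points $q_a,q_a'$, and put
\[
\kappa_0(y)=\frac1{(\ell+|y|)^3(1+|y|/R)},\qquad \kappa(y)=\max_a\max\{\kappa_0(y-q_a),\kappa_0(y-q_a')\}.
\]
Then $\kappa$ is a weight, $|\nabla\kappa|+|\nabla_\bq\kappa|\lesssim\kappa/\ell$, and $\|\kappa_0^\sharp\|_{L^1}\lesssim\Lambda$. Apply \eqref{eq:kernel} to $B_s$ and $B'_s$. Where $r\ge2R$, use also the mean value theorem between $q_a$ and $q_a'$. This gives
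\begin{equation}\label{eq:fields}
\begin{gathered}
|\nabla\alpha|+|\xi|\lesssim(\ell+r)\kappa\le\min\{\ell^{-2},\sqrt{\kappa/\ell}\},\\
|\xi|+|\nabla\xi|+|\nabla_\bq\xi|+|\nabla\nabla_\bq\alpha|\lesssim\kappa,\qquad |\nabla^2\xi|+|\nabla\nabla_\bq\xi|\lesssim\kappa/\ell .
\end{gathered}
\end{equation}
Let $\cM$ and $\cA$ be associated with $\kappa$. For a number $L\ge\Lambda$, set $\Omega=\{Y:\cM(Y)\le2L\}$. We also define
\[
\cP=\cA+|\langle\nu_Y,\nabla_\bq\alpha\rangle|^2,\qquad \cK(f)=\eps\sum_j\int\kappa(y_j)\,|h\nabla_jf|^2\,dY,
\]
and we write $\cK_\Omega$ when the last integral is restricted to $\Omega$. Finally $\phi_\bq=\phi_s(\bq,\cdot)$. The first lemma bounds the energy seen from a tagged particle, provided that its neighborhood is not crowded.

\begin{lem}\label{le:average}
For $0\le s\le t$,
\[
\int\|\cM^{1/2}\phi_\bq\|^2\dm\lesssim\Lambda,\qquad \int\cK_\Omega(\phi_\bq)\dm\lesssim L^2\en,\qquad \int\|1_\Omega\cP^{1/2}\phi_\bq\|^2\dm\lesssim L^2\ell^2 .
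\]
The same bounds hold for $\phi_{\bq'}$.
\end{lem}

The second lemma says that $e^{i\lambda\Theta}$ preserves such bounds. Let $\tau_\lambda$ be the flow of the vector field $\eps\xi$, at fixed $s$, acting on each point of $Y$. Then
\begin{equation}\label{eq:group}
(e^{i\lambda\Theta}f)(Y)=e^{-\frac{i\lambda}h\int\alpha}\prod_je^{\vartheta_\lambda(y_j)}\,f(\tau_\lambda Y),\qquad \vartheta_\lambda=\eps\int_0^\lambda\Big(\frac ih\alpha+\frac12\dv\xi\Big)\circ\tau_{\lambda'}\,d\lambda'.
\end{equation}

\begin{lem}\label{le:flow}
Let $\Phi_\bq(Y)=\sum_a(W\nu_Y)(q_a)$, and define $\Phi_{\bq'}$ likewise. For $|\lambda|\le1$,
\begin{gather*}
\cM\circ\tau_\lambda\lesssim\cM,\qquad \cP\circ\tau_\lambda\lesssim\cP+\ell^2\cM^2,\qquad \cK(e^{i\lambda\Theta}f)\lesssim\cK(f)+\en\,\|\cM^{1/2}f\|^2,\\
|\Phi_\bq\circ\tau_\lambda-\Phi_\bq|+|\Phi_{\bq'}\circ\tau_\lambda-\Phi_{\bq'}|\lesssim\ell^2\cM .
\end{gather*}
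\end{lem}

\begin{proof}[Proof of Lemma~\ref{le:average}]
Exchanging $\bq$ and $\bq'$ preserves $\mathsf m$, $\kappa$ and $\cP$, so we only consider $\phi_\bq$. Fix $\bz$. We regard $(\bq,Y)$ as a configuration $(q_1,\dots,q_N)$ with law $|\phi_s|^2$ and expectation $\E$. Since $\kappa$ is at most a sum of $2p$ translates of $\kappa_0$, it suffices to treat the weight $\kappa_0(\cdot-q_1-z)$ with $z$ fixed. By symmetry, \eqref{eq:pairs} and Proposition~\ref{pr:energy},
\[
\E\int\kappa_0(y-q_1-z)\,d\mu(y)=\E\iint\kappa_0(y-y'-z)\,d\mu\,d\mu\lesssim\Lambda .
\]
This is the first bound.

Call particle $i$ \emph{sparse} if the ball of radius $\ell$ around $q_i$ has $\mu$-mass at most $C_0L\ell^3$. We have $\kappa\gtrsim\ell^{-3}$ within distance $\ell$ of a tagged particle, and $\eps\le\ell^3$. So, for a suitable $C_0$, all tagged particles are sparse when $Y\in\Omega$. The sparse particles in any set of diameter at most $\ell$ have total mass at most $C_0L\ell^3$. Therefore
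\begin{equation}\label{eq:sparse}
\eps\sum_{i\ \mathrm{sparse}}k(q_i)\lesssim L\,\|k^\sharp\|_{L^1}\qquad\text{for all }k\ge0 .
\end{equation}
Let $\varpi$ be a non-negative measure on $M$ which depends symmetrically on the configuration. Averaging over the label of the tagged particle and using \eqref{eq:sparse}, we get
\[
\int_{M^N}1_{\{1\ \mathrm{sparse}\}}\int\kappa_0(y-q_1-z)\,d\varpi(y)\lesssim L\Lambda\int_{M^N}\varpi(M).
\]
The choice $\varpi=\eps\sum_j|h\nabla_j\phi_s|^2\delta_{q_j}$ gives the second bound.

Removing the tagged particles changes $E$ and $\nabla B_s^*\nu$ by $O(\eps/\ell^2)=O(\ell)$ in the uniform norm. The part $\cA$ of the third bound therefore follows from \eqref{eq:global} and the choice
\[
\varpi=|\phi_s|^2\Big(|E\circ X|^2\,dy+\eps^2\sum_{i\ne j}v_*(q_i-q_j)\,\delta_{q_i}\Big).
\]
For the other part, note that $\langle\nu_Y,\nabla_{q_a}\alpha\rangle=(\nabla B_s^*\nu_Y)(q_a)-(\nabla B_s^*\nu_Y)(q_a')$. By symmetry, \eqref{eq:sparse} and \eqref{eq:sharp},
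\[
\E\,1_{\{1\ \mathrm{sparse}\}}|\nabla B_s^*\nu|^2(q_1+z)\lesssim L\,\E\|\nu\|_{(\ell)}^2\lesssim L\ell^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:flow}]
By \eqref{eq:fields} and \eqref{eq:param}, $\eps|\xi|\lesssim\ell$ and $\eps|\nabla\xi|\lesssim1$. So $\tau_\lambda$ moves points by $O(\ell)$ and is uniformly bi-Lipschitz. It changes $\kappa(y_i)$ and $v_*(y_i-y_j)$ by bounded factors. This gives the bound on $\cM$, and it handles all the terms of $\cA$ except the first.

The measure $\mu_{\tau_\lambda Y}-\mu_Y$ is the divergence of $-\eps\int_0^\lambda\xi\,\mu_{\tau_{\lambda'}Y}\,d\lambda'$, and $\nabla g*\dv$ is bounded on $L^2$. Using $|\xi|\lesssim\sqrt{\kappa/\ell}$, $\kappa\le\ell^{-3}$ and \eqref{eq:dens}, we get
\[
\int\kappa\,|(E_{\tau_\lambda Y}-E_Y)\circ X|^2\lesssim\eps^2\ell^{-4}\,\|\omega*(\sqrt\kappa\,\mu_Y)\|_{L^2}^2\lesssim\eps^2\ell^{-6}\cA\le\cA .
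\]
Next, \eqref{eq:fields} and $|\nabla_yw(q_a,y)|\lesssim(\ell+r)^{-2}$ give
\[
|D_\xi\langle\nu_Y,\nabla_\bq\alpha\rangle|\lesssim\eps\ell^{-2}\cM\le\ell\cM,\qquad |D_\xi\Phi_\bq|+|D_\xi\Phi_{\bq'}|\lesssim\eps\ell^{-1}\cM\le\ell^2\cM .
\]
Integration along the flow yields the bounds on $\cP$ and $\Phi$. Finally $h|\nabla\vartheta_\lambda|\lesssim\eps\ell^{-2}+h\eps\ell^{-4}\lesssim\sqrt\en$. Differentiating \eqref{eq:group} and changing variables gives the bound on $\cK$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The left-hand side is bounded, so we may assume that $\delta\Lambda^2$ is small. Let $\chi=\chi_0(\cM/L)$, where $\chi_0$ is smooth, takes values in $[0,1]$, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. The function $\chi$ does not depend on $s$, and
\begin{equation}\label{eq:chi}
|\nabla_{y_j}\chi|\lesssim\frac{\eps\kappa(y_j)}{L\ell}\,1_\Omega\lesssim\frac{\sqrt\en}h,\qquad |\nabla_\bq\chi|\lesssim\frac1\ell .
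\end{equation}
Put $V=e^{i\Theta_s}$, $f=\chi\phi_\bq$, $f'=\chi\phi_{\bq'}$ and
\[
I(s)=\int A\,\langle f',Vf\rangle\dm .
\]
We shall prove that
\begin{equation}\label{eq:goal}
h\,|I'(s)|\lesssim L^2\ell^2 .
\end{equation}
This implies the theorem. Indeed $\Theta_t=0$, and by Lemma~\ref{le:average} and Markov's inequality, removing $\chi$ changes $I(0)$ and $I(t)$ by $O(\sqrt{\Lambda/L})$. The total error is $O(\sqrt{\Lambda/L}+\delta L^2)$, and we take $L=\Lambda(\delta\Lambda^2)^{-2/5}$.

For $0\le\lambda\le1$, let $f_\lambda=e^{i\lambda\Theta}f$ and $f'_\lambda=e^{-i(1-\lambda)\Theta}f'$. By the two lemmas and \eqref{eq:chi}, each of these functions, say $u$, is supported in $\{\cM\lesssim L\}$ and satisfies
\begin{equation}\label{eq:u}
\int\|u\|^2\dm\lesssim1,\qquad \int\cK(u)\dm\lesssim L^2\en,\qquad \int\|\cP^{1/2}u\|^2\dm\lesssim L^2\ell^2 .
\end{equation}

\medskip\noindent\textbf{Step 1: The derivative.}
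Up to an additive constant, which does not affect $I$,
\[
\mathbb H=\mathbb H'+\Phi_\bq+\mathsf s_\bq+\sum_{a=1}^p\mathsf T_{q_a},\qquad \mathbb H'=\sum_j\big(\mathsf T_{y_j}+h^2Q(y_j)\big)+\cV(Y).
\]
Here $\mathsf s_\bq$ is the function
\[
\mathsf s_\bq=\sum_a(h^2Q-\bar v)(q_a)+\frac\eps2\sum_{a,b}w(q_a,q_b)+\eps\sum_{a<b}v(q_a,q_b)+\eps\sum_{a,j}v(q_a,y_j).
\]
Hence $ih\partial_sf=(\mathbb H'+\Phi_\bq)f+\mathsf r_\bq$ in $H^{-1}(M^N)$, where
\begin{equation}\label{eq:rem}
\mathsf r_\bq=[\chi,\mathbb H']\phi_\bq+\chi\sum_a\mathsf T_{q_a}\phi_\bq+\chi\,\mathsf s_\bq\phi_\bq .
\end{equation}
The cutoff $\chi$ is Lipschitz, and the operators \eqref{eq:group} have smooth coefficients. All the following pairings therefore make sense as quadratic forms on $H^1$. We obtain $-ihI'=\int A\,(J_1+J_2)\dm$, with
\[
J_1=\big\langle f',\big([\mathbb H',V]-ih\partial_sV+\Phi_{\bq'}V-V\Phi_\bq\big)f\big\rangle,\qquad J_2=\langle\mathsf r_{\bq'},Vf\rangle-\langle V^*f',\mathsf r_\bq\rangle .
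\]

\medskip\noindent\textbf{Step 2: The cancellation in $J_1$.}
Duhamel's formula gives
\[
[\mathbb H',V]-ih\partial_sV=\int_0^1e^{i(1-\lambda)\Theta}\big([\mathbb H',i\Theta]+h\partial_s\Theta\big)e^{i\lambda\Theta}\,d\lambda .
\]
We have $[\mathsf T,\alpha]=-h^2\cL_{m\nabla\alpha}$. Together with \eqref{eq:comm} and $h\le\ell$, this yields
\[
[\mathbb H',i\Theta]+h\partial_s\Theta=\langle\nu_Y,\partial_s\alpha+W\dv\xi\rangle-ih\eps\sum_j(\cL_{\partial_s\xi+m\nabla\alpha})_j+\mathcal R,
\]
where $\mathcal R$ is the sum of $\eps\sum_j[\mathsf T,\cL_\xi]_j$ and a multiplication operator of size $O(\cA)$. By \eqref{eq:adj}, the right-hand side equals $\Phi_\bq-\Phi_{\bq'}+\mathcal R$. The last estimate of Lemma~\ref{le:flow} lets us move $\Phi_\bq$ to the right of $e^{i\lambda\Theta}$ and $\Phi_{\bq'}$ to the left of $e^{i(1-\lambda)\Theta}$. The long-range potentials then cancel, and
\[
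J_1=\int_0^1\langle f'_\lambda,\mathcal Rf_\lambda\rangle\,d\lambda+O\big(L\ell^2\|f\|\|f'\|\big).
\]
For functions of one particle, an integration by parts gives
\[
\langle u',[\mathsf T,\cL_\xi]u\rangle=\frac{h^2}2\int\Big(\nabla\bar u'\cdot\mathsf b\nabla u+\frac12\,m\nabla(\dv\xi)\cdot(u\nabla\bar u'+\bar u'\nabla u)\Big),
\]
with a matrix $\mathsf b$ such that $|\mathsf b|\lesssim|\xi|+|\nabla\xi|$. By \eqref{eq:fields} and the Cauchy--Schwarz inequality, it follows that
\begin{align*}
|\langle u',\mathcal Ru\rangle|\lesssim{}&\cK(u')^{1/2}\cK(u)^{1/2}+\|\cA^{1/2}u'\|\,\|\cA^{1/2}u\|\\
&+\frac h\ell\Big(\|\cM^{1/2}u'\|\,\cK(u)^{1/2}+\|\cM^{1/2}u\|\,\cK(u')^{1/2}\Big).
\end{align*}
By \eqref{eq:u} and \eqref{eq:param}, $\int|J_1|\dm\lesssim L^2(\en+\ell^2+h\sqrt\en/\ell)\lesssim L^2\ell^2$.

\medskip
Exchanging $\bq$ and $\bq'$ replaces $V$ by $V^*$, so the two terms of $J_2$ are estimated in the same way. We treat $\langle f_0',\mathsf r_\bq\rangle$, where $f_0'=V^*f'$, taking the three terms of \eqref{eq:rem} in turn.

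\medskip\noindent\textbf{Step 3: The cutoff.}
We have
\[
\langle f_0',[\chi,\mathbb H']\phi_\bq\rangle=\frac{h^2}2\sum_j\int m(y_j)\nabla_j\chi\cdot\big(\bar f_0'\nabla_j\phi_\bq-\phi_\bq\nabla_j\bar f_0'\big).
\]
By \eqref{eq:chi}, its modulus is at most a constant times
\[
\frac h\ell\Big(\|f_0'\|\,\cK_\Omega(\phi_\bq)^{1/2}+\|\phi_\bq\|\,\cK(f_0')^{1/2}\Big).
\]
The integral of this is $O(Lh\sqrt\en/\ell)=O(L\ell^2)$.

\medskip\noindent\textbf{Step 4: The kinetic energy of the tagged particles.}
We integrate by parts in $\bq$ at fixed $\bz$. In this step, norms are taken in $L^2(d\mathsf m\,dY)$. By Proposition~\ref{pr:energy} and \eqref{eq:chi}, the contribution is at most a constant times
\[
\sqrt\en\,\big\|h\nabla_\bq(\bar A\chi V^*\chi\phi_{\bq'})\big\|\lesssim\sqrt\en\,\Big(\frac h\ell+\sqrt\en+\int_0^1\|(h\nabla_\bq\Theta)f'_\lambda\|\,d\lambda\Big).
\]
From \eqref{eq:Theta} and \eqref{eq:fields} we get the pointwise bound
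\[
|(h\nabla_\bq\Theta)u|\lesssim\cP^{1/2}|u|+\eps\sum_j\kappa(y_j)|h\nabla_ju|+\frac h\ell\,\cM\,|u| .
\]
By \eqref{eq:u}, $\|(h\nabla_\bq\Theta)f'_\lambda\|\lesssim L\ell+L^{3/2}\sqrt\en+Lh/\ell$. The contribution is thus $O(L^2\ell^2)$.

\medskip\noindent\textbf{Step 5: The short-range potential.}
We have
\[
|\mathsf s_\bq|\lesssim\mathsf s^*_\bq:=\ell^2+\eps\sum_{a<b}v_*(q_a-q_b)+\eps\sum_{a,j}v_*(q_a-y_j).
\]
Since $V\mathsf s^*_\bq V^*=\mathsf s^*_\bq\circ\tau_1$, the contribution is at most a constant times
\[
\int\langle\phi_\bq,\mathsf s_\bq^*\phi_\bq\rangle\dm+\int\langle\phi_{\bq'},(\mathsf s_\bq^*\circ\tau_1)\phi_{\bq'}\rangle\dm .
\]
The first integral is $O(\ell^2)$, by symmetry and \eqref{eq:global}.

In the second, we integrate first in $\bq$, with $\bq'$ and $Y$ fixed. The terms $\eps v_*(q_a-q_b)$ contribute $O(\eps\ell^2R^{-3})=O(\ell^2)$. The point $\tau_1(y)$ depends on $q_a$, with derivative $O(t\eps\ell^{-3})=O(\delta)$. As $\delta$ is small, $q_a\mapsto q_a-\tau_1(y)$ is a diffeomorphism of $M$ with Jacobian close to one. We claim that
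\[
R^{-3}\int_{|q_a-q_a'|\le R}v_*\big(q_a-\tau_1(y)\big)\,dq_a\lesssim\ell^2\kappa_0(y-q_a').
\]
For $|y-q_a'|\le C_1R$, this follows from $\int v_*\lesssim\ell^2$. Otherwise, if $C_1$ is large, $|q_a-\tau_1(y)|\ge|y-q_a'|/2$, and we use $v_*(z)\le\ell^4|z|^{-5}$. By the claim and Lemma~\ref{le:average}, the second integral is $O(\Lambda\ell^2)$. This proves \eqref{eq:goal}.
\end{proof}

\section{Examples}\label{se:examples}

\subsection{Factorized states}

In this subsection $\Psi_0=\psi_0^{\otimes N}$, that is, $\phi_0=1$. Limits are taken as $h\to0$, with $\eps=\eps(h)\to0$. The first theorem puts no restriction on the function $\eps(h)$.

\begin{thm}[Sharp threshold]\label{th:threshold}
The following statements are equivalent.
\begin{enumerate}
\item[(a)] $\eps/h^2\to0$.
\item[(b)] For every $p$, $\ \sup_{t\le T}\Tr\big|\Gamma_t^{(p)}-|\psi_t\rangle\langle\psi_t|^{\otimes p}\big|\to0$.
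\item[(c)] $\inf_{t\le T}\|\Gamma_t^{(1)}\|\to1$.
\end{enumerate}
If $\eps/h^2\to\infty$, the lifetime of the condensate is of order $h/\sqrt\eps$. More precisely, for $t=ch/\sqrt\eps$ the norm $\|\Gamma_t^{(1)}\|$ has a limit, which tends to $1$ as $c\to0$ and to $0$ as $c\to\infty$.
\end{thm}

Condition (c) does not refer to a particular wave function. So when (a) fails, no effective equation for a single wave function can describe the system in trace norm. The next theorem gives the description that replaces it.

\begin{thm}[Random phase]\label{th:gauss}
Assume $\eta:=\max\{\eps^{2/3}/h,h\}\le1$. For all $p$, all $t\in[0,T]$ and all $R\in[\sqrt h,1]$,
\begin{equation}\label{eq:gauss}
\big\|\gamma_t^{(p)}-\cG_t^{(p)}\big\|_R\lesssim\eta^{1/16}\Big(1+\log\frac R{\sqrt h}\Big).
\end{equation}
\begin{enumerate}
\item If $\eps/h^2\to c^2\in[0,\infty)$, then $\gamma_t^{(p)}\to\E\,|e^{ic\theta_t}\rangle\langle e^{ic\theta_t}|^{\otimes p}$ in trace norm.
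\item If $\eps/h^2\to\infty$ and $\eps/h^{3/2}\to0$, then for all $a\in C_0^\infty(M\times\mathbb R^3)$,
\[
\Tr\Big[\gamma_t^{(1)}\,a\Big(q,\frac{h^2}\eps D_q\Big)\Big]\longrightarrow\int_M\int_{\mathbb R^3}a(q,\zeta)\,d\pi_{t,q}(\zeta)\,dq .
\]
Moreover $\|\Gamma_t^{(1)}\|\to0$ at every regular time $t$.
\end{enumerate}
\end{thm}

\begin{remark}
In case 2, at a regular time, the semiclassical measure of $\gamma_t^{(1)}$ is $dq\otimes\delta_0$, while its weak limit is zero. On a compact manifold, the mass of the zero section is the trace of the weak limit plus the mass of the intermediate measure $\nu_{(I)}$, see \cite[Section~3.2.2]{ABN}. Hence $\nu_{(I)}$ vanishes initially and has mass one at time $t$. The separating property of \cite{ABN} is therefore not preserved by the interacting dynamics.
\end{remark}

Since $\mathcal E(0)=-\frac\eps2\iint w^0\le0$, Hypothesis~\ref{hyp} holds with $\en=\max\{\eps^{2/3},h^2\}$. It remains to evaluate the initial term in Theorem~\ref{th:main}.

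\begin{lem}\label{le:product}
Uniformly in $\bq$ and $\bq'$, $\ \langle1,e^{i\Theta_0}1\rangle=\cG_t^{(p)}(\bq,\bq')+O(\delta)$.
\end{lem}
\begin{proof}
We may assume that $\delta$ is small. With $\alpha$ and $\xi$ taken at $s=0$, put $b=\eps\Pi\alpha/h$ and $\mathsf a=ib+\eps\cL_\xi$. The operator $\mathsf a$ is skew-adjoint on $L^2(M)$, it satisfies $\langle1,\mathsf a1\rangle=0$, and
\[
\langle1,e^{i\Theta_0}1\rangle=e^{-\frac{ip\eps}h\int\alpha}\,\langle1,e^{\mathsf a}1\rangle^{N-p}.
\]
The prefactor is $1+O(\delta)$. By Lemma~\ref{le:lin}, \eqref{eq:kernel} and \eqref{eq:param},
\begin{equation}\label{eq:one}
\|b\|_\infty\lesssim\frac{t\eps}{h\ell}\le\delta,\qquad \|\eps\cL_\xi1\|\lesssim\frac{t\eps}{\ell^{3/2}}\le\sqrt\eps\,\delta,\qquad \|\eps\cL_\xi b\|\lesssim\frac{t^2\eps^2}{h\ell^{5/2}}\le\sqrt\eps\,\delta^2 .
\end{equation}
Thus $\|\mathsf a1-ib\|\lesssim\sqrt\eps\,\delta$, and $\|e^{\lambda\mathsf a}b-b\|\le\|\mathsf ab\|\lesssim\delta(\|b\|+\sqrt\eps)$ for $0\le\lambda\le1$. Taylor's formula gives
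\[
\langle1,e^{\mathsf a}1\rangle=1-\int_0^1(1-\lambda)\langle\mathsf a1,e^{\lambda\mathsf a}\mathsf a1\rangle\,d\lambda=1-\tfrac12\|b\|^2+O\big(\delta(\|b\|^2+\eps)\big).
\]
Let $x=\|b\|/\sqrt\eps$. The $(N-p)$-th power is $\exp(-x^2/2+O(\delta(1+x^2)))=e^{-x^2/2}+O(\delta)$. Finally, by Lemma~\ref{le:lin} and \eqref{eq:param},
\[
x=\frac{\sqrt\eps}h\|\Pi(K_t^\ell)^*\sigma\|=\frac{\sqrt\eps}h\|\Pi K_t^*\sigma\|+O(\delta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gauss}]
Here $\ell=\sqrt h\,\eta^{1/6}$ and $\delta\lesssim\eta^{1/3}$. Let $\Delta(\bq,\bz)=(\gamma_t^{(p)}-\cG_t^{(p)})(\bq,\bq+\bz)$. By Proposition~\ref{pr:energy} and \eqref{eq:holder}, a translation of $\bq$ by at most $\ell$ changes $\Delta$ in $L^1(d\bq)$ by
\[
O\big(\ell\sqrt\en/h+t\sqrt{\eps\ell}/h\big)=O(\eta^{1/3}).
\]
Let $A$ be a fixed multiple of the mollification of $\bar\Delta/|\Delta|$ in $\bq$ at the scale $\ell$. Theorem~\ref{th:main} and Lemma~\ref{le:product} give $\|\Delta\|_R\lesssim\eta^{1/15}\Lambda^{2/5}$. Since $\Lambda=1+\log(R/\sqrt h)+\frac16|\log\eta|$, this proves \eqref{eq:gauss}.

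In case 1 we have $\eta\lesssim h^{1/3}$. Taking $R=1$ gives convergence of the kernels in $L^1$, hence weak convergence, hence convergence in trace norm.

In case 2 we have $\eta\to0$, and $R_h:=h^2/\eps=\sqrt h\,\eta^{-3/2}\to0$. The right-hand side of \eqref{eq:gauss} tends to zero for $R=jR_h$, with any fixed $j\ge1$. Write $\gamma=\gamma_t^{(1)}$. By Lemma~\ref{le:scaling} and dominated convergence,
\begin{equation}\label{eq:local}
\gamma(q,q+R_hz)\longrightarrow e^{-d_t(q,z)}\qquad\text{in }L^1_{\rm loc}(M\times\mathbb R^3).
\end{equation}
The trace in the statement is the integral of the left-hand side against the partial Fourier transform of $a$, up to complex conjugation. That transform decays rapidly in $z$, and $\int|\gamma(q,q+R_hz)|\,dq\le1$. The stated limit follows.

It remains to bound $\|\gamma\|$. By \eqref{eq:gauss} and \eqref{eq:holder}, $\|\gamma-1\|_{\sqrt h}\to0$. For $|z|\le\sqrt h$, Proposition~\ref{pr:energy} gives $\int|\gamma(q,q+z)-\gamma(q,q)|\,dq\lesssim\sqrt\eta$. So $\gamma(q,q)\to1$ in $L^1$. Replace $\phi_t(q,\cdot)$ by $\phi_t(q,\cdot)/\|\phi_t(q,\cdot)\|$, or by a fixed unit vector where it vanishes. This produces a density matrix $\hat\gamma$ with $|\hat\gamma(q,q')|\le1$ and $\Tr|\gamma-\hat\gamma|\to0$.

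Partition $M$ into $O(R^{-3})$ cubes $\mathsf c$ of diameter at most $R=jR_h$. Since $\hat\gamma=\sum_{\mathsf c}\hat\gamma^{1/2}1_{\mathsf c}\hat\gamma^{1/2}$,
\[
\|\hat\gamma\|\le\sum_{\mathsf c}\|1_{\mathsf c}\hat\gamma1_{\mathsf c}\|\le\sum_{\mathsf c}\Big(\iint_{\mathsf c\times\mathsf c}|\hat\gamma|\Big)^{1/2}\lesssim\|\hat\gamma\|_R^{1/2}.
\]
By \eqref{eq:local},
\[
\limsup\|\gamma\|^2\lesssim\int_M\int_{|z|\le1}e^{-j\,d_t(q,z)}\,dz\,dq .
\]
At a regular time, this tends to zero as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:threshold}]
Assume (a). By \eqref{eq:gauss} with $R=1$ and \eqref{eq:holder}, $\langle1,\gamma_t^{(p)}1\rangle\to1$ uniformly in $t$. This is equivalent to (b), and (b) implies (c).

If (a) fails, then along a sequence $\eps/h^2$ tends either to some $c^2\in(0,\infty)$ or to infinity. In the first case, take a regular time. The limit of $\gamma_t^{(1)}$ in Theorem~\ref{th:gauss} has a continuous kernel with values in $(0,1]$. By Lemma~\ref{le:scaling} this kernel is not identically $1$. Its Hilbert--Schmidt norm is therefore less than one, and (c) fails.

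In the second case, let $t=ch/\sqrt\eps$. For small $h$ we have $h\le\sqrt\eps$ and $\en=\eps^{2/3}$, so that
\[
\delta=t\max\{\eta,\eta^{1/3}\}\le c\max\{\eps^{1/6},\eps^{1/18}\},\qquad \Lambda\lesssim|\log\eps|\quad\text{for }R=1 .
\]
By Theorem~\ref{th:main} and Lemma~\ref{le:product}, $\gamma_t^{(1)}-\cG_t^{(1)}$ tends to zero against smooth test functions. By the expansion of $K_t$ in Lemma~\ref{le:lin}, $\gamma_t^{(1)}$ converges weakly, hence in trace norm, to the density matrix with kernel
\[
\exp\Big(-\frac{c^2}2\big\|\Pi\,W^0|_{t=0}(\delta_q-\delta_{q'})\big\|^2\Big).
\]
For $q\ne q'$, this kernel tends to $1$ as $c\to0$ and to $0$ as $c\to\infty$. This proves the last assertion, and it shows that (c) fails.
\end{proof}

\subsection{The homogeneous gas}

Take $U=0$, $\rho=1$, $S=0$ and $X_t=\mathrm{id}$, with $T$ arbitrary. Then $K_t\Pi=-(\sin t)\,W^0$, and
\[
\cG_t^{(1)}(x,y)=\exp\Big(-\frac{\eps\sin^2t}{h^2}\big[(g*g)(0)-(g*g)(x-y)\big]\Big),\qquad d_t(q,z)=\frac{\sin^2t}{8\pi}|z| .
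\]
For $h^2\ll\eps\ll h^{3/2}$ and $t\notin\pi\mathbb N$, coherence decays exponentially on the scale of the Bohr radius. The rescaled momenta follow the Cauchy law
\[
d\pi_{t,q}(\zeta)=\frac{c_t\,d\zeta}{\pi^2(c_t^2+|\zeta|^2)^2},\qquad c_t=\frac{\sin^2t}{8\pi}.
\]
If moreover $\eps\le h^{3/2}|\log h|^{-25}$, then \eqref{eq:gauss} with $R=1$ shows that complete condensation is restored at every time $t\in\pi\mathbb N$.

\subsection{Screened states}

The random phase is created by the charge fluctuations of independent particles. We now suppress these fluctuations and take
\begin{equation}\label{eq:jastrow}
\phi_0=Z^{-1/2}\exp\Big(-\frac\beta2NF|_{t=0}\Big),\qquad \beta=\frac1{h\,|\log h|^7},
\end{equation}
where $Z$ normalizes $\phi_0$. This function is smooth. The state $\Psi_0$ is $\psi_0^{\otimes N}$ multiplied by a Jastrow factor, and $|\Psi_0|^2$ is the Gibbs measure of a classical Coulomb gas with background $\rho_0$. The study of condensation in such states goes back to \cite{Re}.

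\begin{thm}\label{th:screened}
Assume \eqref{eq:jastrow} and $\eps\le h^{3/2}|\log h|^{-25}$. Then for every $p$,
\[
\lim_{h\to0}\ \sup_{0\le t\le T}\ \Tr\Big|\Gamma_t^{(p)}-|\psi_t\rangle\langle\psi_t|^{\otimes p}\Big|=0 .
\]
\end{thm}

In the rest of this subsection, $\E$ is the expectation with respect to $P=\phi_0^2$, the coefficients $F,W,m,X,\rho$ are taken at time zero, and $\mathsf l=|\log h|$.

We first check Hypothesis~\ref{hyp}. The mean of $F$ decreases with $\beta$ and is non-positive at $\beta=0$, so $\E F\le0$. In the variables $x_j=X(q_j)$ we have $\Delta_{x_1}(NF)=\rho(x_1)-\eps$ away from collisions, and $P$ vanishes to infinite order at collisions. An integration by parts gives
\[
\beta\,\E|\nabla_{x_1}NF|^2=\E\big[\rho(x_1)-\eps+\nabla\log\rho(x_1)\cdot\nabla_{x_1}NF\big].
\]
Hence $\E|\nabla_{x_1}NF|^2\lesssim1/\beta$ and $\mathcal E(0)\lesssim h^2\beta$. We may take $\en=Ch\,\mathsf l^{-7}$. With $R=1$, we have $\ell^2\asymp h\,\mathsf l^{-7/3}$ and $\Lambda\asymp\mathsf l$. Therefore
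\begin{equation}\label{eq:logs}
\delta\Lambda^2\to0,\qquad \Lambda\ell^2=o(h),\qquad \frac{\eps^{1/3}}\ell\lesssim\mathsf l^{-43/6}=o(\beta h),\qquad \frac{\eps}{\beta\ell}=o(h^2).
\end{equation}
For a vector field $\xi$, put $\mathcal Z_\xi=\beta D_\xi(NF)-\langle\nu,\dv\xi\rangle$. Integration by parts gives
\begin{equation}\label{eq:loop}
\E[D_\xi f]=\E[f\,\mathcal Z_\xi].
\end{equation}
This is the loop equation of the Coulomb gas, used for fluctuations in \cite{Jo,LS}.

\begin{lem}\label{le:screen}
For families of real operators $B\in\sT^{-2}$ and $B'\in\sT^{-1}$, the latter vector-valued,
\[
\int\E\,|\langle\nu,B\delta_q\rangle|\,dq=o(h),\qquad \int\E\,|\mathcal Z_{B'\delta_q}|\,dq=o(1).
\]
\end{lem}
\begin{proof}
In this proof, remainders are measured in $L^1(dq\otimes P)$. Let $\xi=B'\delta_q$ and use the weight $\kappa=\kappa_0(\cdot-q)$, which is comparable to $(\ell+|\cdot-q|)^{-3}$. By Fubini's theorem and \eqref{eq:global}, $\cA=O(\Lambda\ell^2)=o(h)$.

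Since $\E F\le0$, \eqref{eq:Fl} and \eqref{eq:global} at the scale $\eps^{1/3}$ give $\E\|\nu\|_{(\ell)}^2\le\E\|\nu\|^2_{(\eps^{1/3})}\lesssim\eps^{2/3}$. Applying \eqref{eq:sharp} to $\ell(\dv B')^*\in\sT^{-1}$, we find $\langle\nu,\dv\xi\rangle=O(\eps^{1/3}/\ell)$. With \eqref{eq:comm} and \eqref{eq:logs}, this gives
\begin{equation}\label{eq:Z}
\mathcal Z_\xi=-\beta\langle\nu,W\dv\xi\rangle+o(\beta h).
\end{equation}
Now $W\dv B'\in\sT^{-2}$ and $\beta h\le1$, so the second assertion follows from the first.

Let $\varphi=B\delta_q$ and $\mathcal X=\langle\nu,\varphi\rangle$. Choose $\xi=-(\rho\circ X)^{-1}m\nabla\varphi$, which has the form $B'\delta_q$ with $B'\in\sT^{-1}$. In the variable $x$, the function $W\dv\xi$ equals $G_{2\ell^2}*\varphi$ up to a constant. By \eqref{eq:kernel}, $|G_{2\ell^2}*\varphi-\varphi|\lesssim\ell^2\kappa$. Thus $\langle\nu,W\dv\xi\rangle=\mathcal X+O(\cA)$, and \eqref{eq:Z} becomes $\mathcal Z_\xi=-\beta\mathcal X+o(\beta h)$. Moreover
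\[
D_\xi\mathcal X=\eps\int\xi\cdot\nabla\varphi\,d\mu=O(\eps/\ell).
\]
Apply \eqref{eq:loop} to $f=\mathcal X/\sqrt{\mathcal X^2+c^2}$, with $c=\sqrt{\eps/(\beta\ell)}=o(h)$. Since $|f|\le1$ and $|\mathcal X|\le\mathcal Xf+c$,
\[
\int\E|\mathcal X|\,dq\le c+\frac{C\eps}{\beta\ell c}+o(h)=o(h).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:screened}]
We first show that the initial state is condensed. Write a configuration as $(q_1,Y)$, and let $q$ be an independent uniform point. Then
\[
\Big|\log\frac{P(q,Y)}{P(q_1,Y)}\Big|\lesssim\beta\Big(|W\nu(q)|+|W\nu(q_1)|+\ell^2+\eps\sum_j\big(v(q,y_j)+v(q_1,y_j)\big)\Big).
\]
The last sum has mean $O(\ell^2)=o(h)$, and $|W\nu(q)|$ has mean $o(h)$ by Lemma~\ref{le:screen}. For the remaining term, note that $|W\nu|^\sharp\le|W\nu|+2\ell|\nabla W\nu|^\sharp$. By \eqref{eq:sharp}, the mean of $\||W\nu|^\sharp\|_{L^1}$ is $o(h)$. Hence \eqref{eq:sparse} gives
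\[
\E\,1_{\{1\ \mathrm{sparse}\}}|W\nu(q_1)|=o(h)\qquad\text{for each fixed }L .
\]
By \eqref{eq:pairs}, particle $1$ is sparse with probability $1-O(1/L)$. Since $\beta h\le1$, the ratio $P(q,Y)/P(q_1,Y)$ tends to $1$ in probability. The mean of its square root is $\langle1,\gamma_0^{(1)}1\rangle\le1$, which therefore tends to $1$. Equivalently, $\phi_0=1\otimes\Xi+o(1)$ for some unit vector $\Xi\in L^2(M^{N-1})$.

Theorem~\ref{th:main}, with $p=1$, $R=1$ and $A=1$, now gives, uniformly in $t$,
\[
\langle1,\gamma_t^{(1)}1\rangle=\iint\langle\Xi,e^{i\Theta_0}\Xi\rangle\,dq\,dq'+o(1).
\]
Let $\hat\Theta$ be defined by \eqref{eq:Theta} at $s=0$, but acting on all $N$ particles. Then $e^{i\hat\Theta}=e^{\frac{i\eps}h\int\alpha}e^{\mathsf a}\otimes e^{i\Theta_0}$, with $\mathsf a$ as in Lemma~\ref{le:product}. By \eqref{eq:one}, the first factor changes the constant function $1$ by $O(\delta)$ in $L^2$. So $\langle\Xi,e^{i\Theta_0}\Xi\rangle=\langle\phi_0,e^{i\hat\Theta}\phi_0\rangle+o(1)$.

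Put $u_\lambda=e^{i\lambda\hat\Theta}\phi_0$. By \eqref{eq:group}, $|u_\lambda|u_\lambda$ is the image of $P$ under a group of isometries of $L^1$. The generator of this group sends $P$ to $(\frac ih\langle\nu,\alpha\rangle-\mathcal Z_\xi)P$. Using the inequality $|a-b|^2\le2\big||a|a-|b|b\big|$ for complex numbers, we get
\[
\|e^{i\hat\Theta}\phi_0-\phi_0\|^2\le\frac2h\,\E|\langle\nu,\alpha\rangle|+2\,\E|\mathcal Z_\xi| .
\]
By Lemma~\ref{le:screen}, the integral of the right-hand side in $(q,q')$ tends to zero, uniformly in $t$. Thus $\langle1,\gamma_t^{(1)}1\rangle\to1$ uniformly. The general case follows from $1-\langle1,\gamma_t^{(p)}1\rangle\le p\,(1-\langle1,\gamma_t^{(1)}1\rangle)$.
\end{proof}

\begin{remark}
Repulsion and the smallness of the modulated energy are used throughout. Attractive forces, a macroscopic thermal cloud, and times beyond the first singularity of \eqref{eq:EP} are not covered. For $\eps\gtrsim h^{3/2}$, Theorem~\ref{th:threshold} proves that the condensate is destroyed within a time $o(1)$, but we do not describe the microscopic state at times of order one.
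\end{remark}

\appendix
\section{Electrostatic estimates}\label{se:app}

We prove Lemma~\ref{le:coulomb}. Distances in the variables $q$ and $x=X(q)$ are comparable. The Gaussian form of the heat kernel gives, for every $j$,
\begin{equation}\label{eq:gshort}
g^<(z)+|z||\nabla g^<(z)|\le C_j\,|z|^{-1}(1+|z|/\ell)^{-j},
\end{equation}
and $v(q,q')\gtrsim|q-q'|^{-1}$ for $|q-q'|\le\ell$. We also have
\begin{equation}\label{eq:omega}
\omega*\omega\lesssim\omega,\qquad \ell^2\omega\le v_*,\qquad v_*(q-q')\lesssim v(q,q')+\ell^2\omega(q-q').
\end{equation}

\begin{proof}[Proof of \eqref{eq:pairs}]
Partition $M$ into equal cubes $\mathsf c$ whose side lies between $\ell/4$ and $\ell/2$. Two points in the same cube have $v\gtrsim1/\ell$. Hence $\sum_{\mathsf c}\mu(\mathsf c)^2\lesssim\ell F_\ell+\eps$. The matrix with entries $\sup_{\mathsf c\times\mathsf c'}k(y-y')$ has row and column sums $O(\ell^{-3}\|k^\sharp\|_{L^1})$. Schur's test and $\eps\le\ell^3$ give the result.
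\end{proof}

\begin{proof}[Proof of \eqref{eq:dens}]
By \eqref{eq:omega} and $2\sqrt{\kappa(y)\kappa(y')}\le\kappa(y)+\kappa(y')$, the left-hand side is at most a constant times
\[
\ell^2\iint\kappa(y)\,\omega(y-y')\,d\mu_Y\,d\mu_Y\le\eps^2\sum_{i\ne j}\kappa(y_i)v_*(y_i-y_j)+\frac\eps\ell\,\cM\le\cA .\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:comm}]
We have
\[
D_\xi\cV=\int\xi\cdot\nabla W\nu_Y\,d\mu_Y+\eps^2\sum_{i<j}\big(\xi(y_i)\cdot\nabla_i+\xi(y_j)\cdot\nabla_j\big)v(y_i,y_j)-\int\xi\cdot\nabla\bar v\,d\mu_Y .
\]
The last term is $O(\ell^2\cM)$. In the first, write $\mu_Y=dq+\nu_Y$. The part $dq$ gives $-\langle\nu_Y,W\dv\xi\rangle$.

For the remaining terms we pass to the variable $x$, and we keep the letters $\xi,\kappa,\mu_Y,\nu_Y$ for the transported objects. In particular $\nu_Y=\mu_Y-\rho\,dx$. We still have $|\xi|+|\nabla\xi|\lesssim\kappa$, hence
\begin{equation}\label{eq:incr}
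|\xi(x)-\xi(x')|\lesssim|x-x'|\,(1+|x-x'|/\ell)^4\min\{\kappa(x),\kappa(x')\}.
\end{equation}
By \eqref{eq:gshort}, $|(\xi(x_i)-\xi(x_j))\cdot\nabla g^<(x_i-x_j)|\lesssim\kappa(x_i)v_*(x_i-x_j)$. So the sum over pairs is $O(\cA)$.

Write $G=G_{\ell^2}$. Since $\nabla g^>*\nu_Y=G*E_Y$, the term that remains is
\begin{equation}\label{eq:stress}
\int\xi\cdot(G*E_Y)\,d\nu_Y=\int\xi\cdot E_Y\,(G*\nu_Y)+\iint\big(\xi(x)-\xi(x')\big)\cdot E_Y(x')\,G(x-x')\,dx'\,d\nu_Y(x).
\end{equation}
We have $G*\nu_Y=-\dv E_Y+\nu_Y(M)$, with $|\nu_Y(M)|\le p\eps$, and $E_Y$ is a gradient. The first integral on the right of \eqref{eq:stress} is therefore
\[
\int\nabla\xi:\Big(E_Y\otimes E_Y-\frac12|E_Y|^2\,\mathrm{Id}\Big)+\nu_Y(M)\int\xi\cdot E_Y=O(\cA).
\]
By \eqref{eq:incr}, $|\xi(x)-\xi(x')|\,G(x-x')\lesssim\ell\sqrt{\kappa(x)\kappa(x')}\,\omega(x-x')$. So the second integral is at most a constant times
\[
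\int\kappa|E_Y|^2+\ell^2\big\|\omega*\big(\sqrt\kappa\,(\mu_Y+\rho)\big)\big\|_{L^2}^2 .
\]
This is $O(\cA)$, by \eqref{eq:dens} and Young's inequality.
\end{proof}

\begin{proof}[Proof of \eqref{eq:global}]
The bound on the sum of the $v_*$ follows from \eqref{eq:omega} and from \eqref{eq:pairs} with $k=\omega$. In particular $\cA\lesssim F_\ell+\ell^2$ for the weight $\kappa=1$.

Diffeomorphisms preserve Sobolev spaces, so we may estimate $\|\nu\|_{(\ell)}$ in the variable $x$. Take $\nu_1=G_{\ell^2}*\nu$ and $\nu_2=\nu-\nu_1$. Then $\|\nu_1\|_{H^{-1}}^2\lesssim\int|E|^2\le2F_\ell$. The kernel of $(1-\ell^2\Delta)^{-2}$ is the periodization of $e^{-|z|/\ell}/(8\pi\ell^3)$, which is $O(\omega)$. Comparing Fourier multipliers and using \eqref{eq:pairs}, we get
\[
\ell^{-2}\|\nu_2\|_{H^{-2}}^2\lesssim\ell^2\langle\nu,(1-\ell^2\Delta)^{-2}\nu\rangle\lesssim F_\ell+\ell^2 .
\]

Finally, with $u=\nabla S$, the derivative of $F$ at fixed $q_1,\dots,q_N$ is
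\[
\partial_tF=\frac12\iint_{x\ne x'}\big(u(x)-u(x')\big)\cdot\nabla g(x-x')\,d\nu(x)\,d\nu(x').
\]
The contribution of $g^>$ is the left-hand side of \eqref{eq:stress} with $\xi=u$. It is $O(\cA)$ for $\kappa=1$. By \eqref{eq:gshort}, the contribution of $g^<$ is at most a constant times $\eps^2\sum_{i\ne j}v_*(q_i-q_j)+\ell^2$. Both are $O(F_\ell+\ell^2)$.
\end{proof}

\begin{thebibliography}{GrMP}
\bibitem[AC]{AC} T.~Alazard, R.~Carles, Semi-classical limit of Schr\"odinger--Poisson equations in space dimension $n\ge3$, \emph{J. Differential Equations} 233 (2007).
\bibitem[ABN]{ABN} Z.~Ammari, S.~Breteaux, F.~Nier, Quantum mean-field asymptotics and multiscale analysis, arXiv:1701.06423.
\bibitem[AN]{AN} Z.~Ammari, F.~Nier, Mean field propagation of infinite-dimensional Wigner measures with a singular two-body interaction potential, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 14 (2015).
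\bibitem[Be]{Be} R.~Beals, Characterization of pseudodifferential operators and applications, \emph{Duke Math. J.} 44 (1977).
\bibitem[BP]{BP} D.~Bohm, D.~Pines, A collective description of electron interactions III, \emph{Phys. Rev.} 92 (1953).
\bibitem[CLS]{CLS} J.~Chong, L.~Lafleche, C.~Saffirio, From many-body quantum dynamics to the Hartree--Fock and Vlasov equations with singular potentials, \emph{J. Eur. Math. Soc.} 26 (2024).
\bibitem[De]{De} G.~F.~Dell'Antonio, On the limits of sequences of normal states, \emph{Comm. Pure Appl. Math.} 20 (1967).
\bibitem[EY]{EY} L.~Erd\H os, H.-T.~Yau, Derivation of the nonlinear Schr\"odinger equation from a many body Coulomb system, \emph{Adv. Theor. Math. Phys.} 5 (2001).
\bibitem[FC]{FC} R.~P.~Feynman, M.~Cohen, Energy spectrum of the excitations in liquid helium, \emph{Phys. Rev.} 102 (1956).
\bibitem[GMP]{GMP} F.~Golse, C.~Mouhot, T.~Paul, On the mean field and classical limits of quantum mechanics, \emph{Comm. Math. Phys.} 343 (2016).
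\bibitem[GP]{GP} F.~Golse, T.~Paul, Mean-field and classical limit for the $N$-body quantum dynamics with Coulomb interaction, \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem[GrMP]{GrMP} S.~Graffi, A.~Martinez, M.~Pulvirenti, Mean-field approximation of quantum systems and classical limit, \emph{Math. Models Methods Appl. Sci.} 13 (2003).
\bibitem[GLW]{GLW} G.~Guo, H.~Liang, Z.~Wang, Quantum relative entropy and the mean-field limit, arXiv:2605.08652.
\bibitem[HRS]{HRS} E.~Hess-Childs, M.~Rosenzweig, S.~Serfaty, A sharp commutator estimate for all Riesz modulated energies, preprint (2025).
\bibitem[Jo]{Jo} K.~Johansson, On fluctuations of eigenvalues of random Hermitian matrices, \emph{Duke Math. J.} 91 (1998).
\bibitem[KP]{KP} A.~Knowles, P.~Pickl, Mean-field dynamics: singular potentials and rate of convergence, \emph{Comm. Math. Phys.} 298 (2010).
\bibitem[LS]{LS} T.~Lebl\'e, S.~Serfaty, Fluctuations of two dimensional Coulomb gases, \emph{Geom. Funct. Anal.} 28 (2018).
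\bibitem[MC]{MC} C.~Mora, Y.~Castin, Extension of Bogoliubov theory to quasicondensates, \emph{Phys. Rev. A} 67 (2003).
\bibitem[Mo]{Mo} J.~Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965).
\bibitem[Re]{Re} L.~Reatto, Bose--Einstein condensation for a class of wave functions, \emph{Phys. Rev.} 183 (1969).
\bibitem[RoSc]{RoSc} I.~Rodnianski, B.~Schlein, Quantum fluctuations and rate of convergence towards mean field dynamics, \emph{Comm. Math. Phys.} 291 (2009).
\bibitem[RS]{RS} M.~Rosenzweig, S.~Serfaty, Sharp commutator estimates of all order for Coulomb and Riesz modulated energies, preprint (2024).
\bibitem[Se]{Se} S.~Serfaty, Mean field limit for Coulomb-type flows, with an appendix by M.~Duerinckx and S.~Serfaty, \emph{Duke Math. J.} 169 (2020).
\end{thebibliography}
\end{document}
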